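# Ergodic universality of volume-preserving holomorphic automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Stein manifold of dimension at least 2 with the volume density property and infinite volume, for example $\mathbb C^n$. We prove that every aperiodic transformation preserving an infinite measure is isomorphic to a volume-preserving holomorphic automorphism of $X$ acting on its set of unbounded orbits. Such models are dense in the automorphism group, and there are models whose bounded orbits have arbitrarily small total volume. We also construct automorphisms of $\mathbb C^n$, $n\ge2$, that are ergodic for Lebesgue measure. For $n\geq3$, every ergodic transformation of a non-atomic probability space is a first-return map of such an automorphism.

## 1. Introduction

Throughout, $X$ is a connected Stein manifold of dimension $n\ge2$ with the volume density property for a holomorphic volume form $\omega$. This means that the complete divergence-free holomorphic vector fields generate a dense Lie subalgebra of all divergence-free ones [V]. The group $\operatorname{Aut}_\omega(X)$ of holomorphic automorphisms preserving $\omega$ is Polish in the compact-open topology.

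Let $\mu$ be the measure that equals Lebesgue measure in charts where $\omega=dz_1\wedge\dots\wedge dz_n$. **We assume $\mu(X)=\infty$.** Examples are $\mathbb C^n$, all connected linear algebraic groups of dimension at least 2 with a Haar form, and products of $\mathbb C$ with a Stein manifold having the volume density property (see [AL1]).

### Previous results

An automorphism is *chaotic* if any two nonempty open sets are visited by a common periodic orbit. This is equivalent to Devaney's definition [T].

Fornæss and Sibony [FS1] proved that a generic element of $\operatorname{Aut}_\omega(\mathbb C^n)$ is chaotic. Arosio and Lárusson [AL1] proved this on $X$ when $\omega$ is exact. Their recent paper [AL2] removes exactness and obtains, generically, infinite topological entropy, dense homoclinic points and the Kupka–Smale property.

These results are topological. Concerning the invariant measure, Fornæss and Sibony showed that almost every point is recurrent for a generic holomorphic symplectomorphism [FS2, Corollary 3.4]. Analytic Anosov–Katok constructions [FK, B] give ergodicity on real manifolds, which have zero volume in their complexifications. To my knowledge, no automorphism of $\mathbb C^n$ was known to be ergodic for Lebesgue measure.

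### New results

Measure spaces are standard, $\sigma$-finite and non-atomic. A *transformation* is an invertible measure-preserving map. It is *aperiodic* if its periodic points form a null set.

For $f\in\operatorname{Aut}_\omega(X)$, let $\mathcal B(f)$ be the set of points with relatively compact orbit, and let $\mathcal U(f)=X\setminus\mathcal B(f)$. For a transformation $S$ and a set $E$, put
$$Z(S,E)=\bigcap_{i\in\mathbb Z}S^iE.$$
The restriction of $f$ to $\mathcal U(f)$ is aperiodic. Our main theorem says that, for systems of infinite measure, there is no other restriction.

**Theorem A.** *Let $T$ be an aperiodic transformation of an infinite measure space $(Y,\nu)$. Let $f_0\in\operatorname{Aut}_\omega(X)$, let $K_0\subset X$ be compact and $\mathcal O(X)$-convex (possibly empty), and let $\varepsilon>0$. There is $f\in\operatorname{Aut}_\omega(X)$ such that:*

1. *$f$ is $\varepsilon$-close to $f_0$ on $K_0$;*
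2. *$(\mathcal U(f),\mu,f)$ is isomorphic to $(Y,\nu,T)$;*
3. *$\mu\big(\mathcal B(f)\setminus Z(f_0,K_0)\big)<\varepsilon$.*

*If $\omega$ is exact, we can also arrange that $f$ is chaotic and that $\mathcal U(f)$ has positive volume in every nonempty open set.*

Thus each $T$ has a dense set of holomorphic models. Taking $K_0=\varnothing$ gives a model that fills $X$ up to volume $\varepsilon$. Exactness is used only to quote [AL1], and [AL2] can be quoted instead for general $\omega$.

By adding an infinite invariant piece, we obtain the following consequence. *Every aperiodic transformation of a probability space is isomorphic to the restriction of an automorphism of $\mathbb C^2$ with Jacobian 1 to an invariant set of Lebesgue measure 1.* This solves a noncompact holomorphic version of the smooth realization problem. On compact manifolds even smooth realization fails. Infinite entropy is a classical obstruction, and a zero-entropy counterexample is announced in [O].

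On $\mathbb C^n$ we also obtain ergodicity with no exceptional set.

**Theorem B.**

1. *For every $n\ge2$ there is a holomorphic automorphism of $\mathbb C^n$ with Jacobian 1 that is ergodic for Lebesgue measure. In particular, almost every forward orbit is dense.*
2. *Let $n\ge3$ and let $T$ be an ergodic transformation of a probability space. There is such an ergodic automorphism, with no bounded orbit, whose first-return map to some set of volume 1 is isomorphic to $T$.*

The analytic input for Theorem A is a holomorphic counterpart of the Lusin theorem for volume-preserving homeomorphisms (see [AP]).

**Theorem C.** *Let $K\subset X$ be compact and $\mathcal O(X)$-convex, and let $f\in\operatorname{Aut}_\omega(X)$. Let $S$ be any transformation of $(X,\mu)$ that equals $f$ almost everywhere on $K$. Then there are $g_j\in\operatorname{Aut}_\omega(X)$ converging to $f$ uniformly on $K$ and to $S$ almost everywhere on $X$.*

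I do not prove that ergodicity is generic, which would be the full analogue of the Oxtoby–Ulam theorem [OU]. Nor can I make $\mathcal B(f)$ null in Theorem A. Both questions reduce to one statement about volume.

**Corollary D.** *The following are equivalent.*

- *(a) A generic $f\in\operatorname{Aut}_\omega(X)$ is ergodic.*
- *(b) The automorphisms with $\mu(\mathcal B(f))=0$ are dense.*
- *(c) For every aperiodic transformation $T$ of an infinite measure space, the automorphisms $f$ with $(X,\mu,f)$ isomorphic to $T$ are dense.*

Several ideas come from earlier work. Rerouting orbits outside a holomorphically convex compact set goes back to [FS1]. The tower arguments are in the tradition of Rokhlin, Halmos and Alpern [H, AP]. Theorem B uses approximation by conjugation [AK], in dimension 2 in the Baire form of [FH]. Berger [B] combined Runge approximation with commutators of shears in the real-analytic setting.

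## 2. Conventions and standard facts

Measurable sets and maps are taken modulo null sets. We write $A_j\to A$ if $\mu(A_j\triangle A)\to0$.

Let $\operatorname{MPT}(Y)$ be the group of transformations of $Y$. It is Polish in the *weak topology*, where $S_j\to S$ means that $S_jA\to SA$ for all $A$ of finite measure. On $X$ this is equivalent to convergence in measure on compact sets. A transformation of a subset is extended by the identity unless stated otherwise.

We use the following facts.

**(AL)** Let $\xi$ be a divergence-free holomorphic vector field on $X$ whose flow exists up to real time $t$ on a compact set. Then its time-$t$ map is a uniform limit on that set of elements of $\operatorname{Aut}_\omega(X)$. This is the basic Andersén–Lempert consequence of the volume density property; see [V] and [F, Chapter 4].

**(OW)** An $\mathcal O(X)$-convex compact set has a basis of $\mathcal O(X)$-convex compact neighbourhoods. Holomorphic functions and forms defined near it can be approximated uniformly near it by global ones (Oka–Weil). If a holomorphic function maps two such sets into disjoint closed discs, their union is $\mathcal O(X)$-convex (Kallin's lemma).

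**(W)** Let $W\subset\mathbb C^n$ be a union of dyadic cubes of a fixed size. Every element of $\operatorname{MPT}(W)$ is a weak limit, as $\delta\to0$, of maps that permute finitely many dyadic cubes of side $\delta$ in $W$ by translations. This is the weak approximation theorem [H]. Changing each permutation by a transposition, we may take them all even. In particular, involutions generate a dense subgroup of $\operatorname{MPT}(Y)$ for every $Y$.

**(P)** If the supports of a family of 3-cycles form a connected hypergraph, the family generates all finitely supported even permutations of the union of the supports.

**(E)** For $\psi\in L^1$ and $\eta>0$, the set
$$\mathcal E(\psi,\eta)=\{S:\ \|\psi-(u\circ S-u)\|_1<\eta\text{ for some }u\in L^1\}$$
is weakly open. By Hahn–Banach, $S$ is ergodic if and only if it lies in $\mathcal E(\psi,1/k)$ for all $k$ and all $\psi$ in a countable dense set of functions with integral zero. So ergodicity is a $G_\delta$ condition.

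## 3. Proof of Theorem C

Put $U=X\setminus K$. This set is connected, because $X$ has one end and, by the maximum principle, $U$ has no relatively compact component.

Let $\mathcal H$ be the set of $G\in\operatorname{MPT}(U)$ for which there are $h_j\in\operatorname{Aut}_\omega(X)$ with $h_j\to G$ weakly and $h_j\to\mathrm{id}$ uniformly on $K$. Diagonal arguments show that $\mathcal H$ is weakly closed and closed under composition.

It suffices to prove that $\mathcal H=\operatorname{MPT}(U)$. Indeed, we then apply this to $G=f^{-1}S$ and take a subsequence of $g_j=fh_j$.

Fix $p\in U$ and a chart in $U$, centred at $p$, in which $\omega=dz_1\wedge\dots\wedge dz_n$. By (OW), $p$ has a compact neighbourhood $N$ in the chart such that $K\cup N$ is $\mathcal O(X)$-convex.

If $A\subset N$ is compact and polynomially convex in these coordinates, then $K\cup A$ is $\mathcal O(X)$-convex. To see this, apply Oka–Weil to functions equal to a polynomial near $N$ and to zero near $K$.

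For a point $c$, consider the vector field
$$\xi_c=i(z_1-c_1)\partial_{z_1}-i(z_2-c_2)\partial_{z_2}.$$
It generates a circle action, whose time-$\pi$ map is
$$\sigma_c(z)=(2c_1-z_1,\,2c_2-z_2,\,z_3,\dots,z_n).$$
Moreover $\xi_c\lrcorner\,\omega=d\beta$, where $\beta=i(z_1-c_1)(z_2-c_2)\,dz_3\wedge\dots\wedge dz_n$.

### Step 1. Half-turns

*Let $A\subset\operatorname{int}N$ be compact, polynomially convex and invariant under this circle action. Then the map $\sigma_{c,A}$, equal to $\sigma_c$ on $A$ and to the identity elsewhere, lies in $\mathcal H$.*

We may assume $A\neq\varnothing$. Let $L\supset K\cup N$ be a large $\mathcal O(X)$-convex compact set. Choose disjoint open sets $\Omega_0\supset K$ and $\Omega_1\supset A$, with $\Omega_1\subset N$ and $\mu(\Omega_1\setminus A)$ small.

By convexity and compactness, there are nonconstant $h_1,\dots,h_s\in\mathcal O(X)$ with $|h_i|<1$ on $K\cup A$ and
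$$\Pi=\{x\in L:|h_i(x)|\le1\text{ for all }i\}\subset\Omega_0\cup\Omega_1.$$
Take $M>2$ bounding all $|h_i|$ on $L$. For small $\eta>0$ define
$$\Lambda_\eta=\{|\zeta|\le1\}\cup\{1+\eta\le|\zeta|\le M,\ |\arg\zeta|\le\pi-\eta\},$$
$$L_\eta=\{x\in L:h_i(x)\in\Lambda_\eta\text{ for all }i\}.$$

The set $\mathbb C\setminus\Lambda_\eta$ is connected, so $L_\eta$ is $\mathcal O(X)$-convex by Runge's theorem. Also $\mu(L\setminus L_\eta)\to0$ as $\eta\to0$, since each $h_i^{-1}(\mathbb R)$ is null.

The set $\Pi$ is open and closed in $L_\eta$. Hence $L_\eta$ is the disjoint union of the compact sets
$$L^1=\Pi\cap\Omega_1\supset A,\qquad L^0=L_\eta\setminus L^1\supset K.$$

By (OW) there are global holomorphic $(n-2)$-forms $\beta_j$ tending to $\beta$ near $L^1$ and to $0$ near $L^0$. Define divergence-free fields $\xi_j$ by $\xi_j\lrcorner\,\omega=d\beta_j$. They tend to $\xi_c$ near $A$ and to $0$ near $L^0$.

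For large $j$, their time-$\pi$ maps therefore exist on $A\cup L^0$, and they converge uniformly there to $\sigma_{c,A}$. By (AL), $\sigma_{c,A}$ is a uniform limit on $A\cup L^0$ of elements of $\operatorname{Aut}_\omega(X)$. Since $L$ is arbitrarily large and $\mu(L\setminus(A\cup L^0))$ is arbitrarily small, the claim follows.

### Step 2. Three-cycles on measurable sets

Let $D,D'\subset\operatorname{int}N$ be the closed balls of radius $r$ centred at $c$ and $c'=c+\frac32re_1$. Write $\sigma=\sigma_c$, $\sigma'=\sigma_{c'}$ and $Q_0=D\cap D'$. On $Q_0$ we have $r/2\le\operatorname{Re}(z_1-c_1)\le r$, so
$$\sigma Q_0\subset D\setminus D',\qquad \sigma'Q_0\subset D'\setminus D.$$
For measurable $Q\subset Q_0$, let $\gamma_Q$ act by $x\mapsto\sigma x\mapsto\sigma'x\mapsto x$ for $x\in Q$, and trivially elsewhere.

*We claim that $\gamma_Q\in\mathcal H$ for every such $Q$.*

The polynomial map $\pi_c(z)=((z_1-c_1)(z_2-c_2),z_3,\dots,z_n)$ is invariant under the circle action about $c$. For closed convex sets $E,E'\subset\mathbb C^{n-1}$, Step 1 therefore applies to
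$$A=D\cap\pi_c^{-1}E,\qquad A'=D'\cap\pi_{c'}^{-1}E'.$$
Put $a=\sigma_{c,A}$ and $b=\sigma_{c',A'}$. On each triple $\{x,\sigma x,\sigma'x\}$ with $x\in A\cap A'$, they act as the transpositions $(x\ \sigma x)$ and $(x\ \sigma'x)$. Outside these triples they are involutions with disjoint supports. Thus
$$\gamma_{A\cap A'}=(ab)^2\in\mathcal H.$$

The family $\{Q:\gamma_Q\in\mathcal H\}$ contains $Q_0$. It is closed under increasing unions, since $\mathcal H$ is closed. It is closed under proper differences, since $\gamma_{Q\setminus Q'}=\gamma_Q\gamma_{Q'}^2$ for $Q'\subset Q$.

The sets $A\cap A'$ above form a family closed under intersection. By Dynkin's theorem, our family contains the $\sigma$-algebra on $Q_0$ generated by $\pi_c$ and $\pi_{c'}$. The difference of their first components is $\frac32r(z_2-c_2)$. So these maps measurably determine $z$ outside the null set $\{z_2=c_2\}$. This proves the claim.

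### Step 3. All transformations of a small cube

Choose a dyadic rational $r>0$ and an open cube $W\ni p$ with dyadic vertices, so small that the $4r$-neighbourhood of $W$ lies in $N$. Consider the dyadic grid of mesh $\delta\ll r$.

Let $Q\subset W$ be a grid cube with centre $q$. Put $c=q+\frac34re_1$ and $c'=c+\frac32re_1$. Both $\sigma_c$ and $\sigma_{c'}$ preserve the grid. The cube $Q^*=\sigma_cQ$ is centred at $(c+c')/2$, so it lies in $Q_0$. By Step 2, $\mathcal H$ contains a 3-cycle of grid cubes involving $Q^*$ and $Q$.

Now shift both $c$ and $c'$ by $\delta e/2$, where $e=e_1$ or $e=ie_1$. The new half-turns still preserve the grid, and $Q^*$ still lies in both balls. We obtain a 3-cycle involving $Q^*$ and $Q+\delta e$. Other pairs of coordinates give the other directions.

By (P), every even permutation of the grid cubes in $W$ is induced by an element of $\mathcal H$. This element is the identity outside finitely many grid cubes in $N$, and it maps each of those not in $W$ to itself. It therefore differs from the corresponding permutation by translations by $O(\delta)$ almost everywhere. By (W), $\operatorname{MPT}(W)\subset\mathcal H$.

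### Step 4. Globalization

Cover $U$ by countably many cubes as in Step 3. Consider an involution exchanging disjoint sets $E\subset W$ and $E'\subset W'$. Choose a chain $W=W_0,\dots,W_m=W'$ of these cubes in which consecutive members intersect.

If $\mu(E)$ is small enough, there are sets $E_i\subset W_{i-1}\cap W_i$ of measure $\mu(E)$ such that $E,E_1,\dots,E_m,E'$ are pairwise disjoint. Identify them all compatibly with the given involution. Each exchange of two consecutive sets is supported in one cube, so it lies in $\mathcal H$. These exchanges generate the exchange of $E$ and $E'$.

Every involution of $U$ is a countable disjoint union of such small exchanges, so it lies in $\mathcal H$. By (W), $\mathcal H=\operatorname{MPT}(U)$. ∎

## 4. Four measure-theoretic lemmas

Let $S$ be a transformation and $E$ a set of finite measure. An *$E$-string of length $\ell\ge1$* is an orbit segment $x,Sx,\dots,S^\ell x$ with
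$$S^{-1}x\notin E,\qquad x,\dots,S^{\ell-1}x\in E,\qquad S^\ell x\notin E.$$
Distinct strings are disjoint. By Poincaré recurrence, they partition $(E\cup SE)\setminus Z(S,E)$.

**Lemma 1.** *Let $S$ be aperiodic on an infinite measure space, let $C$ have finite measure, and let $a_\ell\ge0$ satisfy $\sum(\ell+1)a_\ell<\infty$. There are sets $A_\ell$ of measure $a_\ell$ such that all the sets $S^iA_\ell$, $0\le i\le\ell$, are pairwise disjoint and miss $C$.*

*Proof.* It suffices to treat one $\ell$, since we can then add its tower to $C$ and continue. The complement $Y'$ of $\bigcup_{i=0}^\ell S^{-i}C$ has infinite measure. Choose $A\subset Y'$ maximal, modulo null sets, with $A,\dots,S^\ell A$ disjoint. Aperiodicity and maximality give $Y'\subset\bigcup_{|i|\le\ell}S^iA$. So $A$ has infinite measure, and we take a subset of measure $a_\ell$. ∎

**Lemma 2.** *Let $S$ be aperiodic on an infinite measure space. Let $K\subset L$ have finite measure, with $Z(S,K)$ null. There are involutions $J_j\to\mathrm{id}$ such that $J_jSJ_j=S$ on $K$ and $Z(J_jSJ_j,L)$ is null.*

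*Proof.* Partition $I=Z(S,L)$ into finite *blocks*: the $K$-strings in $I$, and the remaining single points. By Rokhlin's lemma, $I$ has subsets of arbitrarily small measure that meet almost every orbit in $I$. Let $M$ be the union of the blocks meeting such a subset. Since blocks are finite and $I$ has finite measure, $M$ also has arbitrarily small measure.

By Lemma 1 there is a copy $M'$ of $M$, made of orbit segments of the same lengths as the blocks, which misses $L\cup SL$. Using towers with one extra level, we arrange that the point following each copied segment lies outside $M'\cup L$. Let $J$ exchange the blocks of $M$ with their copies, preserving order.

For $x\in K$, either $x$ and $Sx$ lie in the same block of $M$, or $J$ fixes both. Hence $JSJx=Sx$.

Finally, $Z(JSJ,L)=J\,Z(S,JL)$ and $JL=(L\setminus M)\cup M'$. An $S$-orbit contained in $JL$ cannot meet $M'$. It therefore lies in $I\setminus M$, and such orbits form a null set. ∎

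The next lemma turns approximate agreement into exact agreement.

**Lemma 3.** *Let $E\subset X$ have finite measure, and let $S,g_j\in\operatorname{MPT}(X)$ satisfy $g_jA\to SA$ for all $A\subset E$. Put $Z=Z(S,E)$ and $Z_j=Z(g_j,E)$, and suppose $S$ is aperiodic on $X\setminus Z$. Then there are isomorphisms $\Psi_j:X\setminus Z\to X\setminus Z_j$ such that*
$$\Psi_jS\Psi_j^{-1}=g_j\quad\text{on }E\setminus Z_j,$$
*and $\Psi_jA\to A$ for every $A\subset X\setminus Z$ of finite measure. In particular, $\mu(Z_j\setminus Z)\to0$.*

*Proof.* Let $F_\ell$ be the set of initial points of $E$-strings of length $\ell$ for $S$. Let $F_{j,\ell}\subset F_\ell$ consist of those points that also begin an $E$-string of length $\ell$ for $g_j$.

Induction on $i$ gives $g_j^iA\to S^iA$ for $A\subset F_\ell$ and $0\le i\le\ell$. Together with $g_jE\to SE$, this shows that $F_{j,\ell}\to F_\ell$.

Choose sets $C_j\supset E\cup SE$ of finite measure increasing to $X$. Define $\Psi_j$ in four pieces.

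1. For $x\in F_{j,\ell}$ and $0\le i\le\ell$, put $\Psi_j(S^ix)=g_j^ix$.
2. On $C_j\setminus(E\cup SE\cup g_jE)$, let $\Psi_j$ be the identity.
3. The remaining $E$-strings of $g_j$ have finite total measure. By Lemma 1, choose matching $S$-towers outside $C_j$, and map them onto these strings in order.
4. What remains of the domain and of the range has infinite measure. Use any isomorphism there.

These pieces have disjoint domains and disjoint ranges. Every $E$-string of $g_j$ is the ordered image of an $S$-orbit segment, which gives the conjugacy relation.

Piece 1 gives $\Psi_jA\to A$ for $A\subset S^iF_\ell$. Piece 2 gives it for $A$ of finite measure disjoint from $E\cup SE$. The general case follows by approximation.

Finally, $Z_j\subset E$ is disjoint from $\Psi_j(E\setminus Z)$, which tends to $E\setminus Z$. So $\mu(Z_j\setminus Z)\to0$. ∎

To pass to limits, fix sequences $(Y_i)$ and $(O_i)$ that are dense among the sets of finite measure in $Y$ and in $X$. Given measure-preserving injections $\Phi_k:Y\to X$, the *test sets* of $\Phi_k$ are $Y_i$ and $\Phi_k^{-1}O_i$ for $i\le k$.

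**Lemma 4.** *Suppose that $\eta_k\to0$, and that $\mu(\Phi_lE\triangle\Phi_kE)\le\eta_k$ for all $l>k$ and all test sets $E$ of $\Phi_k$. Suppose that, along a subsequence, $\Phi_k(Y)\cap O\to A\cap O$ for every $O$ of finite measure. Then there is an isomorphism $\Phi:Y\to A$ with $\Phi_kE\to\Phi E$ for every $E$ of finite measure.*

*Proof.* The limit $\varphi(E)=\lim\Phi_kE$ exists for $E=Y_i$, hence for all $E$ of finite measure. The map $\varphi$ preserves measure and finite set operations, and $\varphi(E)\subset A$. It is an isometry, so its range is closed.

For $i\le k$, the set $\varphi(\Phi_k^{-1}O_i)$ is within $\eta_k$ of $\Phi_k(Y)\cap O_i$. So the range contains every $A\cap O_i$, and hence every subset of $A$ of finite measure. An isomorphism of measure algebras of standard spaces is induced by a point isomorphism. ∎

## 5. Proofs of Theorem A and Corollary D

Call $(f,K,\Phi)$ *admissible* if:

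- $f\in\operatorname{Aut}_\omega(X)$, and $K$ is compact and $\mathcal O(X)$-convex;
- $\Phi:Y\to X\setminus Z(f,K)$ is an isomorphism;
- $\Phi T\Phi^{-1}=f$ on $K\setminus Z(f,K)$.

Its *associated transformation* $S$ equals $f$ on $Z(f,K)$ and $\Phi T\Phi^{-1}$ elsewhere. Thus $S=f$ on $K$, and $Z(S,K)=Z(f,K)$.

There is an admissible triple $(f_0,K_0,\Phi_0)$. Indeed, by Lemma 1 we can map suitable $T$-towers onto the $K_0$-strings of $f_0$ and then extend arbitrarily.

Say that admissible triples $(g_j,K_j,\Phi_j)$ *tend to* $(f,K,\Phi)$ if the following hold:

- $K_j\supset K$, and $g_j\to f$ uniformly on $K$;
- $\Phi_jE\to\Phi E$ for all $E$ of finite measure;
- $\mu(Z(g_j,K_j)\setminus Z(f,K))\to0$.

We describe three operations on an admissible triple $(f,K,\Phi)$.

**Perturbation.** *If $g_j\in\operatorname{Aut}_\omega(X)$ tend to $f$ uniformly on $K$, there are admissible triples $(g_j,K,\Phi_j)$ tending to $(f,K,\Phi)$.*

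For compact $A\subset K$, the sets $g_jA$ have the same measure as $fA$ and lie in shrinking neighbourhoods of it. Thus $g_jA\to fA$, and by regularity this holds for all measurable $A\subset K$. Apply Lemma 3 with $E=K$, and put $\Phi_j=\Psi_j\Phi$.

For the next operation, recall that a cycle is *transverse* if 1 is not an eigenvalue of the derivative of its return map. Such a cycle persists under holomorphic perturbations that are uniformly small near it.

**Enlargement.** *Let $L$ be compact and $\mathcal O(X)$-convex, with $K\cup f(K)\subset\operatorname{int}L$. There are admissible triples $(g_j,K_j,\Phi_j)$ tending to $(f,K,\Phi)$ with $K_j=L$. There are also such triples with $K_j=g_j^{-1}L$. If $P\subset\operatorname{int}L$ is a transverse cycle of $f$, we can arrange in either case that $g_j$ has transverse cycles in $\operatorname{int}K_j$ tending to $P$.*

Put $Z=Z(f,K)$. Apply Lemma 2 on $X\setminus Z$ to the sets $K\setminus Z\subset L\setminus Z$. The triples $(f,K,J_j\Phi)$ are admissible and tend to the given one. By a diagonal argument, we may therefore assume that the associated transformation satisfies
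$$Z(S,L)=Z.$$

Take $P=\varnothing$ if no cycle is given. Choose $\mathcal O(X)$-convex compact neighbourhoods $N_j$ decreasing to $K\cup P$. Put $G=f^{-1}S$. Let $G_j$ be the identity on $N_j$ and the first-return map of $G$ on $X\setminus N_j$. This is a transformation, since $\mu(N_j)<\infty$. It differs from $G$ on a set of measure at most $2\mu(N_j\setminus K)$, so $G_j\to G$.

Apply Theorem C to $N_j$, $f$ and $fG_j$, with sufficient accuracy for each $j$. We get automorphisms $g_j$ that tend to $S$ weakly and to $f$ uniformly on $K$, and that have transverse cycles tending to $P$.

Lemma 3 with $E=L$ now gives the triples with $K_j=L$. For the second choice, apply Lemma 3 to $S^{-1}$ and $g_j^{-1}$. The resulting relation is equivalent to $\Psi_jS\Psi_j^{-1}=g_j$ on $g_j^{-1}L\setminus Z(g_j,L)$. It remains to note that $Z(g_j,g_j^{-1}L)=Z(g_j,L)$, and that $g_j^{-1}L\supset K$ for large $j$.

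For the third operation, call $(g,K)$ *$\eta$-stable* if
$$\mu(Z(h,K)\triangle Z(g,K))<\eta$$
for all $h\in\operatorname{Aut}_\omega(X)$ sufficiently close to $g$ on $K$. Let $v$ be the limit, as $\delta\to0$, of the infimum of $\mu(Z(h,K))$ over all $h\in\operatorname{Aut}_\omega(X)$ that are $\delta$-close to $f$ on $K$.

**Stabilization.** *For every $\eta>0$ there are automorphisms $g$, arbitrarily close to $f$ on $K$, such that $(g,K)$ is $\eta$-stable and $\mu(Z(g,K))<v+\eta$.*

Choose an arbitrarily small open neighbourhood of $f$, for uniform convergence on $K$, on which $\mu(Z(h,K))>v-\eta/4$. Choose $g$ in it with $\mu(Z(g,K))<v+\eta/4$.

If $h$ is close to $g$ on $K$, then by compactness $Z(h,K)$ lies in a small neighbourhood of $Z(g,K)$. Hence $\mu(Z(h,K)\setminus Z(g,K))<\eta/4$. Comparing total measures gives $\mu(Z(g,K)\setminus Z(h,K))<3\eta/4$, as required.

### The construction

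Let $(C_m)$ be a compact exhaustion of $X$. Let $(U_m,V_m)$ enumerate the pairs from a countable basis of nonempty relatively compact open sets. Starting from $(f_0,K_0,\Phi_0)$, perform the following steps in round $m=1,2,\dots$.

**(a)** If $\omega$ is exact, use Perturbation to make the automorphism chaotic, with a transverse cycle through $U_m$ and $V_m$. Such automorphisms are dense by [AL1, Section 5]. The compact invariant set $Z(f,K)$ is then nowhere dense, so $\mu(U_m\setminus Z(f,K))>0$. If $\omega$ is not exact, omit this step.

**(b)** Use Enlargement with $C_m\subset\operatorname{int}L$, retaining the cycle from (a) if there is one. Take the new compact set to be $L$ when $m$ is even, and the preimage of $L$ when $m$ is odd.

**(c)** Use Stabilization and Perturbation to make the pair $2^{-m}$-stable.

Denote the successive triples by $(f_k,K_k,\Phi_k)$, and put $Z_k=Z(f_k,K_k)$. Once the $k$-th triple is chosen, we choose $0<\eta_k<2^{-k}\varepsilon$ and require, for all $l>k$,
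$$\sup_{K_k}\operatorname{dist}(f_l,f_k)<\eta_k,\qquad
\mu(Z_l\setminus Z_k)<\eta_k,\qquad
\mu(\Phi_lE\triangle\Phi_kE)<\eta_k, \tag{1}$$
where $E$ runs over the test sets of $\Phi_k$. At any step only finitely many strict inequalities must be preserved, and each operation can be made arbitrarily small. So these requirements can be met.

We take $\eta_k$ small enough for the following to hold.

- After (a), $\eta_k<\mu(U_m\setminus Z_k)$. We also add $\Phi_k^{-1}U_m$ to the test sets.
- After (b), every holomorphic map within $\eta_k$ of $f_k$ on $K_k$ retains the cycle through $U_m$ and $V_m$, if there is one. If $m$ is odd, the image of every such map contains $C_m$. This is possible by Rouché's theorem, since $f_k(K_k)=L$.
- After (c), the stability inequality holds for all automorphisms within $\eta_k$ of $f_k$ on $K_k$.

### The limit

The even rounds ensure that the $K_k$ exhaust $X$. By (1), $f_k$ converges locally uniformly to a holomorphic map $f$ with $f^*\omega=\omega$. It is injective by Hurwitz's theorem and surjective by the odd rounds. So $f\in\operatorname{Aut}_\omega(X)$, and assertion 1 holds.

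If $k$ is the last index of round $m$, stability gives
$$\mu(Z(f,K_k)\triangle Z_k)<2^{-m}. \tag{2}$$
The sets $Z(f,K_k)$ increase to $\mathcal B(f)$. From (1) and (2) we get $\mu(\mathcal B(f)\setminus Z_0)\le\eta_0<\varepsilon$, which is assertion 3.

By (2), along these indices $\Phi_k(Y)\cap O\to\mathcal U(f)\cap O$ for all $O$ of finite measure. Lemma 4 gives a limit isomorphism $\Phi:Y\to\mathcal U(f)$.

Let $E\subset Y$ have finite measure. Then $\mu(\Phi_kE\setminus K_k)\to0$, so admissibility gives
$$\mu(\Phi_kTE\,\triangle\,f_k\Phi_kE)\to0.$$
Since $f_k\to f$ weakly, $\Phi TE=f\Phi E$. This proves assertion 2.

If $\omega$ is exact, $f$ has a cycle through each pair $U_m,V_m$, so it is chaotic. The extra test set in (a) gives $\mu(\Phi(Y)\cap U_m)>0$. ∎

**Proof of Corollary D.** An ergodic automorphism has no invariant set of finite positive measure, because $\mu(X)=\infty$. So (a) implies (b).

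If (b) holds, then $v=0$ in every Stabilization. At the end of round $m$ we therefore have $\mu(Z_k)<2^{-m}$, and (2) gives $\mu(\mathcal B(f))=0$. This proves (c).

Finally, (c) applied to an ergodic $T$ shows that ergodic automorphisms are dense. By (E), this gives (a). ∎

## 6. Proof of Theorem B for $n\ge3$

From now on $X=\mathbb C^n$, with the standard volume form.

Every measurable function on $\mathbb C^d$ is an almost everywhere limit of polynomials. For the indicator of a square in $\mathbb C$, apply Runge's theorem to a large disc from which we remove a thin neighbourhood of the boundary of the square and a thin channel joining it to the outside. Products, linear combinations and limits in measure give the general case.

Consequently, a *measurable shear* $z\mapsto z+\varphi(z)e_j$, with $\varphi$ independent of $z_j$, is a weak limit of holomorphic shears. If $\varphi$ is 1-periodic in $z_1$, the approximating functions can be taken 1-periodic too, by using the variable $e^{2\pi iz_1}$.

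Let $\tau(z)=z+e_1$, and let $\Sigma=\{0\le\operatorname{Re}z_1<1\}$. In this section, elements of $\operatorname{MPT}(\Sigma)$ are extended to $\mathbb C^n$ so as to commute with $\tau$.

**Lemma 5.** *Every $\Gamma\in\operatorname{MPT}(\Sigma)$ is a weak limit of elements of $\operatorname{Aut}_\omega(\mathbb C^n)$ that commute with $\tau$.*

*Proof.* These limits form a closed group containing the periodic measurable shears. Let $Q\subset\Sigma$ be a dyadic cube of side $\delta\le1/2$. Take $j\ne l$, $e\in\{\pm e_j,\pm ie_j\}$ and $e'\in\{\pm e_l,\pm ie_l\}$, with $Q+\delta e$ and $Q+\delta e'$ in $\Sigma$.

Let $a$ translate $Q+\mathbb Ce_j+\mathbb Ze_1$ by $\delta e$ and fix everything else. Define $b$ in the same way from $e_l$ and $e'$. Both are periodic measurable shears, and their supports meet exactly in $Q+\mathbb Ze_1$. Their commutator $aba^{-1}b^{-1}$ is the periodic extension of the 3-cycle $(Q,\ Q+\delta e,\ Q+\delta e')$. Now apply (P) and (W). ∎

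Let $\mathcal C$ be the conjugacy class of $\tau$ in $\operatorname{Aut}_\omega(\mathbb C^n)$, and let $t(z)=z+e_n$. For $q\ge2$ and $\lambda=e^{2\pi i/q}$, define the screw motion
$$P_q(z)=(\lambda z_1+1,\ \lambda^{-1}z_2,\ z_3,\dots,z_{n-1},\ z_n+1/q).$$
Then
$$P_q\in\mathcal C,\qquad P_q^{\,q}=t,\qquad P_q\to\tau\quad(q\to\infty). \tag{3}$$
The last two statements are immediate. For the first, put $c=1/(1-\lambda)$. The map
$$z\mapsto\big(e^{-2\pi iz_n}(z_1-c),\ e^{2\pi iz_n}z_2,\ z_3,\dots,z_n\big)$$
has Jacobian 1 and conjugates $P_q$ to translation by $e_n/q$. That translation is conjugate to $\tau$ by an element of $SL_n(\mathbb C)$.

Let $\Sigma_0$ be a bounded set whose projections to the $z_1$-plane and the $z_n$-plane have diameter less than $1/2$. *Then $\Sigma_0$ is wandering for $P_q$ when $q$ is large*, meaning that its iterates are disjoint. Indeed, if $q\nmid j$, then $P_q^j$ moves the first coordinate of a point of $\Sigma_0$ by
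$$|\lambda^j-1|\,|z_1-c|\ \ge\ |1+(\lambda-1)z_1|\ >\ 1/2.$$
If $q\mid j$ and $j\ne0$, it moves the last coordinate by a nonzero integer.

### Models

Let $T$ be ergodic on the probability space $(Y,\nu)$. A set $M$ of positive measure cuts almost every orbit into finite *columns*, each running from a visit to $M$ to just before the next one. Let $b_M(y)\in M$ be the first point of the column of $y$.

A *model* is a triple $(f,M,\Phi)$ with $f\in\mathcal C$ and
$$\Phi(y)=f^{m(y)}\iota(b_M(y)).$$
Here $\iota$ is an isomorphism of $M$ onto an $f$-wandering set, and $m:Y\to\mathbb Z$ is measurable and strictly increasing along each column.

The map $\Phi$ is a measure-preserving injection. If $Ty\notin M$, the first return of $\Phi y$ to $\Phi(Y)$ is $\Phi Ty$, and it occurs at time $r(y)=m(Ty)-m(y)$. An initial model is given by $f=\tau$, $M=Y$ and an isomorphism of $Y$ onto the unit cube.

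**Lemma 6.** *Let $(f,M,\Phi)$ be a model, let $L$ be compact, let $\mathcal A$ be a finite family of measurable subsets of $Y$, and let $\eta>0$. There is a model $(f',M',\Phi')$, with $f'$ arbitrarily close to $f$ in $\operatorname{Aut}_\omega(\mathbb C^n)$, such that:*

- *$M'\subset M$ and $\nu(M')<\eta$;*
- *$\mu(\Phi'E\triangle\Phi E)<\eta$ for $E\in\mathcal A$;*
- *$r'=r$ on $Y\setminus T^{-1}M$, except on a set of measure less than $\eta$;*
- *$\mu\big(L\setminus\bigcup_{j\in\mathbb Z}f'^{\,j}\Phi'(Y)\big)<\eta$.*

*Proof.* After a conjugation we may assume $f=\tau$. Let $\pi:\mathbb C^n\to\Sigma$ be the projection along $\tau$-orbits. Then $\pi\Phi$ is a measure-preserving injection on $M$.

Choose $M'\subset M$ with $0<\nu(M')<\eta$. The $M'$-column starting at $b$ consists of consecutive $M$-columns, starting at points $b=b_0,b_1,\dots,b_{N(b)-1}$.

Choose $\Sigma_0\subset\Sigma$ as above with measure $\nu(M')$, and an isomorphism $\iota':M'\to\Sigma_0$. The sets $t^i\Sigma_0\subset\Sigma$, $i\in\mathbb Z$, are disjoint. Choose $\Gamma\in\operatorname{MPT}(\Sigma)$ with
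$$\Gamma(t^i\iota'b)=\pi\Phi(b_i)\quad(0\le i<N(b)),\qquad
\Gamma^{-1}\big(\pi L\setminus\pi\Phi M\big)\subset\bigcup_{i<0}t^i\Sigma_0.$$
This is possible because the two conditions concern disjoint sets of finite measure.

For suitable integers $i(y),l(y)$ we then have
$$\Gamma^{-1}\Phi(y)=t^{i(y)}\tau^{l(y)}\iota'(b_{M'}(y)).$$
Along each $M'$-column the pairs $(i,l)$ increase lexicographically. If $Ty\notin M$, then $i(Ty)=i(y)$ and $l(Ty)-l(y)=r(y)$.

Given a large $q$, call an $M'$-column *good* if $|l|<q/2$ throughout it. The measure of the union of the good columns tends to 1 as $q\to\infty$. On good columns put $m'=qi+l$, which is strictly increasing. On the others, let $m'(y)$ be the position of $y$ in its column. Define
$$\Phi_q(y)=P_q^{\,m'(y)}\iota'(b_{M'}(y)).$$
Then $(P_q,M',\Phi_q)$ is a model, and $r'(y)=r(y)$ whenever $y$ lies in a good column and $Ty\notin M$. By (3), for fixed $i$ and $l$,
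$$P_q^{\,qi+l}=t^iP_q^{\,l}\longrightarrow t^i\tau^l. \tag{4}$$
Splitting a set $E$ according to the values of $(i,l)$, we obtain $\Phi_qE\to\Gamma^{-1}\Phi E$.

By construction, $\Gamma^{-1}L\subset\Omega:=\bigcup_{i,l}t^i\tau^l\Sigma_0$. By Lemma 5, choose $g\in\operatorname{Aut}_\omega(\mathbb C^n)$ commuting with $\tau$ and so close to $\Gamma$ that
$$\mu(L\setminus g\Omega)<\eta,\qquad \mu(g\Gamma^{-1}\Phi E\triangle\Phi E)<\eta\quad(E\in\mathcal A).$$
With $g$ fixed, put $f'=gP_qg^{-1}$ and $\Phi'=g\Phi_q$.

As $q\to\infty$ we have $f'\to g\tau g^{-1}=\tau$, and the first three conditions hold for large $q$. For the fourth, finitely many sets $gt^i\tau^l\Sigma_0$ cover $L$ up to measure less than $\eta$. By (4), they are limits of the sets $f'^{\,qi+l}g\Sigma_0$, which lie in the union of the iterates of $\Phi'(Y)$. ∎

### The limit

Let $L_k$ be the closed ball of radius $k$. Apply Lemma 6 repeatedly, with $L=L_k$ and $\eta<2^{-k}$ at step $k$, to obtain models $(f_k,M_k,\Phi_k)$. For each $k\ge1$ there is $N_k$ such that
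$$\bigcap_{|j|\le N_k}f_k^jL_k=\varnothing,\qquad
\mu\Big(L_k\setminus\bigcup_{|j|\le N_k}f_k^j\Phi_k(Y)\Big)<2^{-k}. \tag{5}$$
The first condition holds because $f_k$ is conjugate to a translation. Both conditions are open in $f_k$ and $\Phi_k(Y)$.

Make the successive changes small enough that:

- $f_k$ converges to some $f\in\operatorname{Aut}_\omega(\mathbb C^n)$;
- $\Phi_k(Y)$ converges to a set $A$ of volume 1;
- Lemma 4 gives a limit isomorphism $\Phi:Y\to A$;
- (5) holds for every $k$ with $f$ and $A$ in place of $f_k$ and $\Phi_k(Y)$.

Then $f$ has no nonempty compact invariant set, and hence no bounded forward or backward orbit. The iterates of $A$ cover almost all of $\mathbb C^n$.

By Borel–Cantelli, for almost every $y$ the return times $r_k(y)$ are eventually defined and constant. Call this constant $r(y)$. For $E\subset\{r=\ell\}$, passing to the limit in the models gives
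$$f^\ell\Phi E=\Phi TE,\qquad \mu(f^j\Phi E\cap A)=0\quad(0<j<\ell).$$
So the first-return map of $f$ to $A$ is $\Phi T\Phi^{-1}$.

An $f$-invariant set therefore meets $A$ in a set of measure 0 or 1. Since the iterates of $A$ cover almost everything, the invariant set is null or conull. Thus $f$ is ergodic. ∎

## 7. Proof of Theorem B for $n=2$

Let $R_t(z,w)=(e^{2\pi it}z,e^{-2\pi it}w)$. For $\psi\in L^1(\mathbb C^2)$, put $\mathsf A\psi=\int_0^1\psi\circ R_t\,dt$.

Fix $q\ge2$. Let $\mathcal G$ be the centralizer of $R_{1/q}$ in $\operatorname{Aut}_\omega(\mathbb C^2)$, and define
$$\mathsf N(\psi)=\inf_{g\in\mathcal G}\|\mathsf A(\psi\circ g)\|_1.$$

**Lemma 7.** *If $\int\psi=0$, then $\mathsf N(\psi)=0$.*

*Proof.* The functional $\mathsf N$ is 1-Lipschitz on $L^1$. It is invariant under composition with elements of the weak closure of $\mathcal G$. Also, $\mathsf N(\psi)$ depends only on $\sum_{k=0}^{q-1}\psi\circ R_{k/q}$.

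Let $\Delta=\{0<\arg\zeta<2\pi/q\}$ and $\lambda=e^{2\pi i/q}$. A measurable shear $(z,w+\varphi(z))$ on $\Delta\times\mathbb C$ extends to one commuting with $R_{1/q}$, by setting $\varphi(\lambda z)=\lambda^{-1}\varphi(z)$. This extension lies in the weak closure of $\mathcal G$: approximate $\varphi$ by polynomials $p$, and replace $p$ by $q^{-1}\sum_k\lambda^kp(\lambda^kz)$.

Suppose $\psi$ is supported in $\Delta\times\mathbb C$, and let $v=(0,v_2)$. Write $\psi_v=\psi(\cdot+v)$. We claim that
$$\mathsf N(\psi)=\mathsf N(\psi_v),\qquad
\mathsf N(\psi)\le\mathsf N\Big(\frac{\psi+\psi_v}{2}\Big). \tag{6}$$
The equality follows by taking $\varphi=v_2$ on $\Delta$.

For the inequality, fix $g\in\mathcal G$. Partition $\Delta$ into countably many cells $C$ of diameter less than $\rho$, and let $\chi$ take independent fair random signs $\chi_C$ on the cells. The shear $s$ with $\varphi=v_2(1+\chi)/2$ on $\Delta$ satisfies
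$$\psi\circ s=\frac{\psi+\psi_v}{2}+\chi\theta,\qquad \theta=\frac{\psi_v-\psi}{2}.$$

Let $g_1$ be the first component of $g$. It has no critical point, whereas every holomorphic function invariant under all $R_t$ is critical at $0$. So for almost every $x$, the real-analytic function $t\mapsto g_1(R_tx)$ is nonconstant. The image $m_x$ of the finite complex measure $\theta(gR_tx)\,dt$ under this function therefore has no atoms. Consequently
$$\mathbb E\,\big|\mathsf A((\chi\theta)\circ g)(x)\big|
=\mathbb E\,\Big|\sum_C\chi_C\,m_x(C)\Big|
\le\Big(\sum_C|m_x(C)|^2\Big)^{1/2}\longrightarrow0\quad(\rho\to0).$$
The left side is dominated by the integrable function $\mathsf A(|\theta|\circ g)$. Hence some choice of partition and signs makes $\|\mathsf A((\chi\theta)\circ g)\|_1$ as small as we wish. Since $\mathsf N(\psi)=\mathsf N(\psi\circ s)$ and $g$ was arbitrary, (6) follows. The same argument applies with $z$ and $w$ interchanged.

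Now let $\int\psi=0$. Replacing $\psi$ by the restriction of $\sum_k\psi\circ R_{k/q}$ to $\Delta\times\mathbb C$, we may assume it is supported there. By density, we may also assume that it is a finite linear combination of indicators of dyadic cubes of side $\delta$ in $\Delta\times\mathbb C$.

Apply the inequality in (6) successively with $v=(0,2^k\delta)$ and $v=(0,2^ki\delta)$, for $0\le k<m$. Next translate in $w$ so that the support lies in $\Delta\times\Delta$. Then perform the same averaging in $z$. We obtain
$$\mathsf N(\psi)\le\Big\|2^{-4m}\sum_{v\in\delta\{0,\dots,2^m-1\}^4}\psi_v\Big\|_1,$$
where $\mathbb C^2$ is identified with $\mathbb R^4$. The right side tends to $0$ as $m\to\infty$, because $\psi$ is a finite linear combination of differences of indicators of grid cubes. ∎

Let $\mathcal R$ be the closure in $\operatorname{Aut}_\omega(\mathbb C^2)$ of the set of maps $hR_\alpha h^{-1}$, with $h\in\operatorname{Aut}_\omega(\mathbb C^2)$ and $\alpha\in\mathbb R$. It is a Baire space, and the maps $hR_{p/q}h^{-1}$ with $q\ge2$ are dense in it.

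Fix such a map, a function $\psi\in L^1$ with integral zero, and $\eta>0$. By Lemma 7 there is $g$ commuting with $R_{1/q}$ such that $\tilde\psi=\psi\circ h\circ g$ satisfies $\|\mathsf A\tilde\psi\|_1<\eta$.

For irrational $\alpha$, the Birkhoff averages of $\tilde\psi$ under $R_\alpha$ converge in $L^1$ to $\mathsf A\tilde\psi$. Each of these averages differs from $\tilde\psi$ by a coboundary $u\circ R_\alpha-u$ with $u\in L^1$. Therefore
$$(hg)R_\alpha(hg)^{-1}\in\mathcal E(\psi,\eta).$$
As $\alpha\to p/q$, this map tends to $hR_{p/q}h^{-1}$.

Thus $\mathcal E(\psi,\eta)\cap\mathcal R$ is open and dense in $\mathcal R$. By (E) and Baire's theorem, a generic element of $\mathcal R$ is ergodic.

Finally, an invertible ergodic transformation of a non-atomic space is conservative. So, in every dimension, almost every forward orbit of our ergodic automorphisms visits each member of a countable basis of open sets. This completes the proof of Theorem B. ∎
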